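# Gapped spin chains: Ground states at almost linear cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the computation of the ground state of a chain of $n$ quantum spins with nearest-neighbour interactions and a spectral gap. This state has low-rank approximations with $n^{1+o(1)}$ parameters, whereas the known guarantees for finding them are polynomial in $n$ with substantially larger exponents. We construct a deterministic algorithm that reaches accuracy $\varepsilon$ with at most $n\exp(C\log^\kappa(n/\varepsilon))$ operations, for any $\kappa>3/4$. Only the gap of the full Hamiltonian is assumed. The method alternates error reduction and low-rank recompression inside a multilevel hierarchy, which confines each iteration to a window of polylogarithmic length. For translation invariant chains, it yields the ground state energy with $(n/\varepsilon)^{o(1)}$ operations.

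## 1 Introduction

The ground state of a spin chain solves an eigenvalue problem whose dimension is exponential in the length of the chain. In practice, it is computed in a low-rank tensor format by the density matrix renormalization group (DMRG) [21]. One sweep of this method has cost linear in the length, but it can stall in local minima. For gapped chains, there are also methods with guaranteed success and polynomial cost. We are concerned with whether such a guarantee is compatible with essentially linear scaling.

### 1.1 Problem formulation

On $(\mathbb C^d)^{\otimes n}$, where $d,n\ge2$, let
$$H=\sum_{i=1}^{n-1}h_i,$$
with Hermitian $h_i$ acting on the sites $i$ and $i+1$.

**Assumptions 1.1.** One has $\|h_i\|\le1$. The lowest eigenvalue $E$ of $H$ is simple, with normalized eigenvector $\Omega$. All other eigenvalues are at least $E+\Delta$, for a given $\Delta\in(0,1]$.

Nothing is assumed about the spectra of parts of the chain. Interactions of finite range are covered by grouping sites, and periodic chains by folding.

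We regard $d$ and $\Delta$ as fixed. We count arithmetic operations in exact arithmetic, with $O(k^3)$ operations for an eigenvalue or singular value decomposition of a $k\times k$ matrix.

We also need auxiliary problems of the same kind. A *chain with constants $(q,g,\gamma)$* is a nearest-neighbour Hamiltonian with site dimensions at most $q$, terms of norm at most $g$, a unique ground state, and gap at least $\gamma$. For any such $H$, with ground state $\Omega$ and energy $E$, we set
$$\operatorname{exc}_H(\psi):=\frac{\langle\psi,(H-E)\psi\rangle}{\|\psi\|^2},\qquad \|\xi\|_H^2:=\langle\xi,(H-E+1)\xi\rangle .$$
For $\|\psi\|=1$ and a suitable phase of $\Omega$, the gap gives
$$\|\psi-\Omega\|^2\le\tfrac2\gamma\operatorname{exc}_H(\psi),\qquad \|\psi-\Omega\|_H^2\le\bigl(1+\tfrac2\gamma\bigr)\operatorname{exc}_H(\psi).\tag{1.1}$$

The *compression* of an operator $O$ to a subspace with orthogonal projector $P$ is the restriction of $POP$ to that subspace.

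### 1.2 Low-rank approximability

Each cut between consecutive sites turns a vector into a matrix, with singular values $\sigma_1\ge\sigma_2\ge\dots$. The *rank* of the vector is the largest rank of these matrices. A vector of rank $r$ on $m$ sites is stored as a tensor train, or matrix product state, with $O(mr^2)$ parameters for bounded site dimensions. Sums, inner products, orthogonalizations and compressions of nearest-neighbour operators cost $m$ times a polynomial in the ranks and site dimensions.

The same cost bound holds for truncation to rank $r$ by successive singular value decompositions, which we denote by $\mathrm T_r$. By [19],
$$\|x-\mathrm T_rx\|^2\le\sum_{\text{cuts}}\sum_{j>r}\sigma_j^2\le m\inf_{\operatorname{rank}y\le r}\|x-y\|^2 .\tag{1.2}$$

We use the following consequence of the area law analysis of Arad, Kitaev, Landau and Vazirani [2]; see also [11].

**Theorem 1.2** ([2, 11]). *Let $\kappa_0>3/4$. There is $C=C(q,g,\gamma,\kappa_0)$ such that for every chain with constants $(q,g,\gamma)$, every cut and every $\delta\in(0,\frac12]$, the singular values of the ground state satisfy*
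$$\sum_{j>r}\sigma_j^2\le\delta^2\quad\text{whenever}\quad r\ge\exp\bigl(C|\log\delta|^{\kappa_0}\bigr).$$

Unequal site dimensions are reduced to equal ones by adding levels with an energy penalty.

### 1.3 Guiding questions

By (1.2) and Theorem 1.2, $n(n/\varepsilon)^{o(1)}$ parameters suffice to represent $\Omega$ with error $\varepsilon$. This suggests two questions.

(I) *Can such a representation always be found with $n(n/\varepsilon)^{o(1)}$ operations?*

(II) *Can the energy be found with far fewer than $n$ operations if the chain is translation invariant, or if it differs in one term from a chain that has already been treated?*

### 1.4 Relation to previous work

Hastings [10] proved that $\Omega$ has approximations of polynomial rank. Dynamic programming [1, 20] finds approximations at a cost exponential in the rank, which led to the subexponential algorithm in [2]. Landau, Vazirani and Vidick [16] gave the first polynomial-time algorithm. It was improved by Huang [12] and extended to degenerate ground states by Chubb and Flammia [7].

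The best guarantees known to us are those of Arad, Landau, Vazirani and Vidick [4]. They obtain $n^{O(1)}$ in general. For frustration-free chains with a unique ground state they obtain $\tilde O(nM(n))$, where $M(n)\ge n^2$ is the cost of multiplying two $n\times n$ matrices. These methods allow intermediate ranks that are polynomial in $n$. We are not aware of an almost linear bound even in the frustration-free case.

Concerning (II), Huang [13] computes the energy per site of a gapped chain at a cost polynomial in $1/\varepsilon$. The related problem of local approximation is studied in [8]. Almost linear cost is known for thermal states at inverse temperature $o(\log n)$ [15], which does not reach the ground state. Recent rank bounds for ground states with long-range interactions [14] and in two dimensions [18] concern the existence of approximations.

### 1.5 Novelty of the paper and outline

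We answer both questions affirmatively. For every $\kappa>3/4$, the cost in (I) is at most
$$n\exp\bigl(C\log^\kappa(n/\varepsilon)\bigr),$$
and in (II) the leading factor $n$ disappears. The exponent one in (I) is optimal, since the input has $n-1$ terms.

Our starting point is the treatment of parametric PDEs by Bachmayr, Cohen and Dahmen [5], which builds on [6]. They tie the operation count to the size of a good low-rank representation by the following mechanism. One first reduces the error by enough to pay for the quasi-optimality factor in (1.2), and then recompresses before the ranks have grown too far. The price depends on the number of tensor modes and on the condition number. For infinitely many parameters, they use a multilevel structure to control which parts of the operator are active.

For a spin chain, the number of modes and the relevant condition number are both of order $n$. We therefore build a multilevel hierarchy in which each step is a problem on $O(w)$ modes with condition number $O(w)$, where $w$ is polylogarithmic in $n/\varepsilon$. On these problems, the mechanism of [5] has subpolynomial cost. Three facts make the reduction possible:

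- The exterior of any interval can be replaced by boundary terms from a fixed finite set, without closing the gap.
- Joining two intervals changes their ground states only near the junction.
- Each level of the hierarchy amplifies the energy error by only a polylogarithmic factor.

Enumerating boundary data is an idea from [1, 20, 16], and merging along a binary tree is taken from [4]. The locality argument uses the Gaussian filtering of [10]; see [9] for related statements.

The algorithm is described in §2, the boundary terms in §3, and the merging step in §4. The main results are proved in §5. Two estimates of standard type are proved in Appendix A.

## 2 A generic algorithm

A *boundary term* is a Hermitian matrix on $\mathbb C^s\otimes\mathbb C^d$ for some $s\ge1$. We call its first factor an *auxiliary site*, and write $0$ for the zero matrix with $s=1$. For an interval $I=(a,b]=\{a+1,\dots,b\}$ and boundary terms $\theta,\theta'$, let
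$$H(I,\theta,\theta'):=\theta+\sum_{a<i<b}h_i+\theta' .$$
This operator acts on the sites of $I$ and on one auxiliary site at each end. The term $\theta$ couples the left auxiliary site to site $a+1$, and $\theta'$ couples the right one to site $b$. In particular, $H=H((0,n],0,0)$.

Given a finite set $\Theta\ni0$ of boundary terms, we compute a table of approximate ground states of these models.

> **Algorithm 2.1.**
> 1. Bisect $(0,n]$ repeatedly, as evenly as possible, into a binary tree of intervals whose leaves are single sites.
> 2. For each leaf $I$ and all $\theta,\theta'\in\Theta$, let $\psi(I,\theta,\theta')$ be a normalized ground state of $H(I,\theta,\theta')$.
> 3. Proceeding upwards, for each $I$ with left child $I_1$ and right child $I_2$, and for all $\theta,\theta'\in\Theta$, compute the candidates
> $$\mathrm{MERGE}\bigl(\psi(I_1,\theta,\varphi),\,\psi(I_2,\varphi',\theta')\bigr),\qquad\varphi,\varphi'\in\Theta .$$
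> Let $\psi(I,\theta,\theta')$ be a candidate of least energy with respect to $H(I,\theta,\theta')$.
> 4. Return $\psi((0,n],0,0)$.

The routine MERGE will always return a unit vector of rank at most a prescribed $r$.

**Remark 2.2.** Most of the models need not have a gap, and we make no claim on the accuracy of their table entries. It suffices that one consistent family of models is solved accurately. The algorithm does not need to identify this family.

## 3 Boundary models

### 3.1 Block energies

In this subsection, $H$ is any chain with constants $(q,g,\gamma)$, and $C,c>0$ depend only on $g$. For a block $X$ of consecutive sites, let $\mathcal H_X$ be its Hilbert space and $H_X$ the sum of the terms contained in $X$. Set
$$K_X:=H_X-\min\operatorname{spec}H_X\ge0 .$$
For the empty block, $\mathcal H_X=\mathbb C$ and $K_X=0$.

If the chain is divided into consecutive blocks $X,W,Y$, at most two terms connect different blocks. Hence
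$$\|H-E-K_X-K_W-K_Y\|\le4g .\tag{3.1}$$

The next estimate, in which $t_+=\max\{t,0\}$, is a version of a result in [3]. It is proved in Appendix A.

**Lemma 3.1.** *For every block $X$, every $\tau\ge0$ and every vector $\psi$,*
$$\langle\psi,(K_X-\tau)_+\psi\rangle\le C\bigl(e^{-c\tau}+\|\psi-\Omega\|_H^2\bigr).$$

It allows us to remove directions of high block energy with little loss in the energy norm.

**Lemma 3.2.** *Let $X,W,Y$ be as above, let $\tau\ge1$, and let $\psi\in\mathcal X\otimes\mathcal H_W\otimes\mathcal Y$ with subspaces $\mathcal X\subset\mathcal H_X$, $\mathcal Y\subset\mathcal H_Y$. Let $Z_X,Z_Y\ge0$ be operators on $\mathcal X,\mathcal Y$ such that*
$$K_X\le\tau+Z_X,\qquad K_Y\le\tau+Z_Y$$
*as quadratic forms on these subspaces. Set*
$$P:=\mathbf 1(Z_X\le\tfrac12)\otimes\mathrm I\otimes\mathbf 1(Z_Y\le\tfrac12),\qquad\zeta:=\langle\psi,(Z_X+Z_Y)\psi\rangle .$$
*Then*
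$$\|P\psi-\Omega\|_H^2\le C\bigl(\|\psi-\Omega\|_H^2+\tau\zeta+e^{-c\tau}\bigr).$$

*Proof.* Let $\xi=\psi-P\psi$. Since $\mathrm I-P\le2(Z_X+Z_Y)$, we have $\|\xi\|^2\le2\zeta$. By (3.1),
$$\|\xi\|_H^2\le(3\tau+4g+1)\|\xi\|^2+\bigl\langle\xi,\bigl(Z_X+Z_Y+(K_W-\tau)_+\bigr)\xi\bigr\rangle .$$
The operator in the last term is nonnegative and commutes with $P$. Replacing $\xi$ by $\psi$ in this term can thus only increase it. The claim follows from Lemma 3.1 and the triangle inequality. ∎

### 3.2 A finite set of boundary terms

Consider models on adjacent intervals $(a,k]$ and $(k,b]$. Their tensor product contains two auxiliary sites between the sites $k$ and $k+1$. Let $J$ be the linear map, of norm one, that removes these two sites by taking the inner product with the first basis vector on each.

**Proposition 3.3.** *There are a finite set $\Theta\ni0$ of boundary terms and a constant $c_0\in(0,1)$, depending only on $d$ and $\Delta$, with the following property. Under Assumptions 1.1, there exist $\theta_a,\theta_b'\in\Theta$ for $0\le a<n$ and $0<b\le n$, with $\theta_0=\theta_n'=0$, such that:*

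*(i) Each $H_{a,b}:=H((a,b],\theta_a,\theta_b')$ has a unique ground state $\Omega_{a,b}$ and gap at least $\Delta/2$.*

*(ii) For $a<k<b$, one has $|\langle\Omega_{a,b},J(\Omega_{a,k}\otimes\Omega_{k,b})\rangle|\ge c_0$.*

*Proof.* Theorem 1.2 with $\delta=\frac12$ gives $\sigma=\sigma(d,\Delta)\in(0,1]$ such that the largest singular value of $\Omega$ is at least $\sigma$ at every cut. Set $\eta:=\sigma^3\sqrt\Delta/24$.

For $0<a<n$, let $\Pi_a$ project onto the leading $s$ left singular vectors of $\Omega$ at the cut after site $a$, or onto all of them if there are fewer. Define
$$Z_a:=(K_{(0,a]}-\tau)_++\mathrm I-\Pi_a,\qquad\mathcal L_a:=\operatorname{ran}\mathbf 1(Z_a\le\tfrac12).$$
On $\mathcal L_a$ we have the form bounds $K_{(0,a]}\le\tau+\frac12$ and $\mathrm I-\Pi_a\le\frac12$. The second shows that $\Pi_a$ is injective on $\mathcal L_a$, so $\dim\mathcal L_a\le s$. Define $\mathcal R_b\subset\mathcal H_{(b,n]}$ in the same way from the right singular vectors, and set $\mathcal L_0=\mathcal R_n=\mathbb C$.

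By Lemma 3.1,
$$\langle\Omega,Z_a\Omega\rangle\le Ce^{-c\tau}+\sum_{j>s}\sigma_j^2 ,$$
and likewise on the right. Apply Lemma 3.2 with $\psi=\Omega$. Choosing first $\tau$ and then $s$ sufficiently large, in terms of $d$ and $\Delta$ only, we obtain
$$\|P_{a,b}\Omega-\Omega\|_H\le\eta\quad\text{for all }a<b,\tag{3.2}$$
where $P_{a,b}$ projects onto $\mathcal L_a\otimes\mathcal H_{(a,b]}\otimes\mathcal R_b$.

For $0<k<n$, let $u_k,v_k$ be a leading pair of singular vectors of $\Omega$ at the cut after site $k$. Choose orthonormal bases of $\mathcal L_k$ and $\mathcal R_k$ such that the projections of $u_k$ and $v_k$ onto these spaces are multiples of the first basis vectors.

In these bases, the compression of $K_{(0,a]}+h_a$ to $\mathcal L_a\otimes\mathbb C^d$ is a boundary term of norm at most $\tau+2$. Let $\Theta$ consist of $0$ and of finite $\eta^2$-nets, in operator norm, of all boundary terms with this norm bound and auxiliary dimension at most $s$. Let $\theta_a\in\Theta$ be within $\eta^2$ of the compression, and choose $\theta_b'$ analogously.

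Up to an additive constant, $H_{a,b}$ now differs by at most $2\eta^2$ from the compression of $H-E$ to $\operatorname{ran}P_{a,b}$. We include this constant in $H_{a,b}$ for the rest of the proof. By (3.2), $\operatorname{exc}_H(P_{a,b}\Omega)\le4\eta^2$. The min-max principle shows that the lowest eigenvalue of $H_{a,b}$ is at most $6\eta^2$ and the second is at least $\Delta-2\eta^2$. This proves (i).

Viewed as a vector on the full chain, $\Omega_{a,b}$ satisfies $\operatorname{exc}_H(\Omega_{a,b})\le8\eta^2$. By (1.1), with a suitable phase,
$$\|\Omega_{a,b}-\Omega\|\le4\eta/\sqrt\Delta=\sigma^3/6 .\tag{3.3}$$

To prove (ii), consider for vectors on the full chain the form
$$F(x,y,z):=\bigl\langle x,\;(\mathrm I\otimes v_k^*)y\,\otimes\,(u_k^*\otimes\mathrm I)z\bigr\rangle .$$
It is bounded by $\|x\|\|y\|\|z\|$, and $F(\Omega,\Omega,\Omega)=\sigma_1^3\ge\sigma^3$. By (3.3),
$$|F(\Omega_{a,b},\Omega_{a,k},\Omega_{k,b})|\ge\sigma^3/2 .$$
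By the choice of bases, this value of $F$ is the inner product in (ii) times a scalar of modulus at most one. Hence (ii) holds with $c_0=\sigma^3/2$. ∎

We fix this $\Theta$ and call the $H_{a,b}$ the *reference models*. They are chains with constants $(q,g,\Delta/2)$, where $q$ and $g$ depend only on $d$ and $\Delta$.

## 4 Merging by local low-rank iteration

Fix $\kappa_0\in(3/4,1)$. In this section, $C$, $c$ and the numbered constants depend only on $d,\Delta,\kappa_0$. Given an integer accuracy parameter $p\ge\log n$, we set
$$w:=\lceil C_1p\rceil,\qquad\ell:=\lceil C_2\sqrt w\log w\rceil,\qquad r:=\lceil\exp(C_3p^{\kappa_0})\rceil .\tag{4.1}$$
The constants $C_1$ and $C_2$ are chosen below. By Theorem 1.2 and (1.2), we can choose $C_3$ such that $r\ge q$ and every $\Omega_{a,b}$ is within $e^{-p}$ of a vector of rank at most $r$.

### 4.1 The merging scheme

The inputs are unit vectors $\psi_1,\psi_2$ of rank at most $r$ for the models $H(I_1,\theta,\varphi)$ and $H(I_2,\varphi',\theta')$. Let $H^0$ be the sum of these two Hamiltonians on the concatenated chain, and set
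$$\psi^0:=\psi_1\otimes\psi_2,\qquad H':=H(I_1\cup I_2,\theta,\theta').$$

The *window* $W$ consists of the last $w$ sites of the first chain and the first $w$ sites of the second. Auxiliary sites are counted, and a chain with fewer than $w$ sites is included entirely. Let $X$ and $Y$ be the blocks to the left and right of $W$, and let $W'$ be $W$ without the two inner auxiliary sites. The operators $H_X,H_Y$ are the same for $H^0$ and $H'$.

**(S1) Reduction of the outer blocks.** Compute the reduced density matrix $\rho$ of $\psi^0$ on $X$, as a positive definite operator on its range $\mathcal X$. We have $\dim\mathcal X\le r$. Let $M$ be the compression of $H_X-\langle\psi^0,H_X\psi^0\rangle-w$ to $\mathcal X$, and set
$$Z_X:=\rho^{-1/2}\bigl(\rho^{1/2}M\rho^{1/2}\bigr)_+\rho^{-1/2},\qquad\mathcal U_X:=\operatorname{ran}\mathbf 1(Z_X\le\tfrac12).$$
Define $Z_Y$ and $\mathcal U_Y$ in the same way, and let $P$ be the projector onto $\mathcal U_X\otimes\mathcal H_W\otimes\mathcal U_Y$.

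**(S2) The window problem.** Form the compression $\hat H$ of $H'$ to
$$\mathcal S:=\mathcal U_X\otimes\mathcal H_{W'}\otimes\mathcal U_Y .$$
We regard $\mathcal U_X$ and $\mathcal U_Y$ as single sites, so that $\hat H$ is a nearest-neighbour operator on at most $2w$ sites. Set $z_0:=JP\psi^0\in\mathcal S$. If $z_0=0$, return an arbitrary normalized product vector.

**(S3) Error reduction and recompression.** For $j=0,\dots,2p-1$, let $x_j$ be a unit vector minimizing the Rayleigh quotient of $\hat H$ on
$$\operatorname{span}\{z_j,\hat Hz_j,\dots,\hat H^\ell z_j\},$$
and set $z_{j+1}:=\mathrm T_rx_j$. Return $z_{2p}/\|z_{2p}\|$, viewed as a vector on the chain of $H'$.

The output has rank at most $r$. At the cuts of the window problem this is enforced by $\mathrm T_r$. Inside $X$ and $Y$, the tensor train factors of the inputs are retained.

Step (S3) is the iteration of [5, §2], with Krylov steps in place of Richardson steps and with a fixed target rank. Step (S1) keeps the spectral width of $\hat H$ of order $w$ rather than $n$. Without it, our error bound would lose a power of $n$ on every level of the tree.

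### 4.2 Convergence analysis

Suppose now that the two input models are $H_{a,k}$ and $H_{k,b}$, so that $H'=H_{a,b}$. We write
$$\Omega^0:=\Omega_{a,k}\otimes\Omega_{k,b},\qquad\Omega':=\Omega_{a,b},\qquad\beta:=\langle\Omega',J\Omega^0\rangle,$$
and $E^0,E'$ for the two ground state energies. Both $H^0$ and $H'$ are chains with constants $(q,g,\Delta/2)$, and $|\beta|\ge c_0$.

The following locality statement is proved in Appendix A.

**Lemma 4.1.** *If $C_1$ is sufficiently large, there is a linear map $G:\mathcal H_W\to\mathcal H_{W'}$ with $\|G\|\le1$ such that, extending $G$ by the identity on $X$ and $Y$,*
$$\|G\Omega^0-\beta\Omega'\|\le Ce^{-p}.$$

The map $G$ is used only in the analysis, to show that $\mathcal S$ contains a good approximation of $\Omega'$. The next lemma shows that (S3) finds one.

**Lemma 4.2.** *Suppose that $\hat H$ has spectral width at most $C_0w$, gap at least $\Delta/4$, and normalized ground state $\hat\Omega$. Suppose also that*

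- *$|\langle\hat\Omega,z_0\rangle|\ge\frac{c_0}2\|z_0\|>0$, and*
- *$\hat\Omega$ is within distance $\mu$ of a vector in $\mathcal S$ of rank at most $r$, where $\sqrt{2w}\,\mu\le\frac14$.*

*If $C_1$ and $C_2$ are sufficiently large, then*
$$\operatorname{exc}_{\hat H}(z_{2p})\le Cw\,(e^{-2p}+w\mu^2).$$

*Proof.* Let $t_j$ be the tangent of the angle between $z_j$ and $\hat\Omega$, so that $t_0\le2/c_0$. Let $\hat E$ be the lowest eigenvalue of $\hat H$.

Let $\pi$ be the Chebyshev polynomial of degree $\ell$ for the interval $[\hat E+\Delta/4,\hat E+C_0w]$. It is bounded by one on this interval, and
$$|\pi(\hat E)|\ge\tfrac12\exp\bigl(\ell\sqrt{\Delta/(C_0w)}\bigr).$$
Comparing $x_j$ with $\pi(\hat H)z_j$ gives
$$\operatorname{exc}_{\hat H}(x_j)\le4C_0w\,t_j^2\exp\bigl(-2\ell\sqrt{\Delta/(C_0w)}\bigr).$$
For sufficiently large $C_2$, (1.1) therefore yields $\|x_j-\hat\Omega\|\le t_j/w^2$, with a suitable phase. By (1.2),
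$$\|z_{j+1}-\hat\Omega\|\le(1+\sqrt{2w})\,w^{-2}t_j+\sqrt{2w}\,\mu .$$

Choose $C_1$ so large that $(1+\sqrt{2w})w^{-2}\le c_0/8$. If $t_j\le2/c_0$, the right side is at most $\frac12$, and then $t_{j+1}$ is at most twice the right side. By induction,
$$t_{j+1}\le1\quad\text{and}\quad t_{j+1}\le\tfrac12t_j+2\sqrt{2w}\,\mu$$
for all $j$. Hence $t_{2p}\le C(e^{-p}+\sqrt w\,\mu)$. Finally, $\operatorname{exc}_{\hat H}(z_{2p})\le C_0w\,t_{2p}^2$. ∎

**Proposition 4.3.** *There is $C_4\ge1$ with the following property. Suppose that $\psi_1$ and $\psi_2$ have excess energy at most $x$ in their reference models, and set $\bar x:=x+ne^{-2p}$. If $C_4p^4\bar x\le1$, then*
$$\operatorname{exc}_{H'}\bigl(\mathrm{MERGE}(\psi_1,\psi_2)\bigr)\le C_4p^4\bar x .$$

*Proof.* Each smallness condition below is implied by $C_4p^4\bar x\le1$ when $C_4$ is sufficiently large.

*Step 1: the effect of (S1).* We have $\operatorname{exc}_{H^0}(\psi^0)\le2x\le2$. Thus $\|\psi^0-\Omega^0\|_{H^0}^2\le Cx$ by (1.1), with a suitable phase. By (3.1),
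$$m_X:=\langle\psi^0,K_X\psi^0\rangle\in[0,\,2+4g].$$
The operator $M$ is the compression of $K_X-m_X-w$. By construction, $Z_X\ge0$ and $Z_X\ge M$. Therefore
$$K_X\le\tau+Z_X\quad\text{on }\mathcal X,\qquad\tau:=w+2+4g .\tag{4.2}$$

Let $N\ge0$ be the compression of $(K_X-w)_+$ to $\mathcal X$. Then $M\le N$. If $Q$ projects onto the positive spectral subspace of $\rho^{1/2}M\rho^{1/2}$, we obtain
$$\langle\psi^0,Z_X\psi^0\rangle=\operatorname{tr}(Q\rho^{1/2}M\rho^{1/2})\le\operatorname{tr}(\rho N)=\langle\psi^0,(K_X-w)_+\psi^0\rangle .$$
By Lemma 3.1, this is at most $C(e^{-cw}+x)\le C\bar x$ for sufficiently large $C_1$. The same estimates hold for $Y$. Lemma 3.2 now gives
$$\|P\psi^0-\Omega^0\|_{H^0}^2\le Cp\,\bar x .\tag{4.3}$$

By (4.2), the compressions of $K_X$ and $K_Y$ to $\mathcal U_X$ and $\mathcal U_Y$ lie between $0$ and $\tau+\frac12$. Apart from these and a constant, $\hat H$ contains at most $2w$ terms, each of norm at most $g$. Its spectral width is therefore at most $C_0w$, with $C_0$ depending only on $g$.

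*Step 2: a trial vector in $\mathcal S$.* Applying (3.1) to both chains gives
$$H'-E'+1\le K_X+K_Y+Cw,\qquad K_X+K_Y\le H^0-E^0+4g .$$
The map $G$ of Lemma 4.1 has norm at most one and commutes with $K_X$ and $K_Y$. Consequently,
$$\|G\xi\|_{H'}^2\le Cw\,\|\xi\|_{H^0}^2\quad\text{for all }\xi .\tag{4.4}$$

The vector $y:=GP\psi^0$ belongs to $\mathcal S$, and
$$y-\beta\Omega'=G(P\psi^0-\Omega^0)+(G\Omega^0-\beta\Omega').$$
We bound the first term by (4.3) and (4.4). For the second, we use Lemma 4.1 and $\|H'-E'+1\|\le Cn$. This yields
$$\|y-\beta\Omega'\|_{H'}^2\le Cp^2\bar x .$$
In particular, $\|y\|\ge c_0/2$. Since $(H'-E')\Omega'=0$, it follows that $\operatorname{exc}_{H'}(y)\le Cp^2\bar x$.

The lowest eigenvalue $\hat E$ of $\hat H$ thus satisfies
$$0\le\hat E-E'\le Cp^2\bar x\le\Delta/4 .\tag{4.5}$$
By the min-max principle, the second eigenvalue of $\hat H$ is at least $E'+\Delta/2$. Hence $\hat H$ has gap at least $\Delta/4$. By (1.1), its ground state satisfies $\|\hat\Omega-\Omega'\|^2\le Cp^2\bar x$, with a suitable phase.

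*Step 3: the iteration.* We have $\|z_0\|\le1$ and
$$|\langle\hat\Omega,z_0\rangle|\ge|\beta|-\|\hat\Omega-\Omega'\|-\|P\psi^0-\Omega^0\|\ge c_0/2 .$$

Take a vector of rank at most $r$ within $e^{-p}$ of $\Omega'$, and project it orthogonally onto $\mathcal S$. This projection acts separately on $X$ and $Y$, so it does not increase the rank at any cut of the window problem. It also fixes $\hat\Omega$. We may therefore take
$$\mu=e^{-p}+\|\hat\Omega-\Omega'\|,\qquad\mu^2\le Cp^2\bar x,$$
and then $\sqrt{2w}\,\mu\le\frac14$. Lemma 4.2 gives $\operatorname{exc}_{\hat H}(z_{2p})\le Cp^4\bar x$. Adding (4.5) completes the proof. ∎

## 5 Complexity analysis

### 5.1 The ground state

We first answer question (I).

**Theorem 5.1.** *Let $\kappa>3/4$, let $\varepsilon\in(0,\frac12]$, and let Assumptions 1.1 hold. With parameters chosen in terms of $d,\Delta,\kappa,n,\varepsilon$ only, Algorithm 2.1 returns a unit vector $\psi$ in tensor train form such that*
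$$\min_{|z|=1}\|\psi-z\Omega\|\le\varepsilon,\qquad0\le\langle\psi,H\psi\rangle-E\le\varepsilon^2 .$$
*Its rank is at most*
$$T:=\exp\bigl(C\log^\kappa(n/\varepsilon)\bigr),\qquad C=C(d,\Delta,\kappa),$$
*and the number of operations is at most $nT$.*

*Proof.* Fix $\kappa_0\in(3/4,\min\{\kappa,1\})$. Let $\lambda:=3+\log(n/\varepsilon)$ and $p:=\lceil A\lambda\log\lambda\rceil$, where $A\ge1$. Define
$$e_j:=(2C_4p^4)^j\,n\,e^{-2p}.$$
For $j\le\lceil\log_2n\rceil$,
$$\log e_j\le C\lambda(1+\log A+\log\lambda)-2A\lambda\log\lambda .$$
We can thus fix $A=A(d,\Delta,\kappa)$ such that $e_j\le\Delta\varepsilon^2/2$ for all these $j$.

We claim that for each node $(a,b]$ of height at most $j$, the entry $\psi((a,b],\theta_a,\theta_b')$ has excess energy at most $e_j$ with respect to $H_{a,b}$. For leaves, the excess is zero.

Suppose that the claim holds for $j$, and let $(a,b]$ have children $(a,k]$ and $(k,b]$ of height at most $j$. One of the candidates in step 3 uses $\varphi=\theta_k'$ and $\varphi'=\theta_k$. Since
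$$C_4p^4(e_j+ne^{-2p})\le e_{j+1}\le1,$$
Proposition 4.3 shows that this candidate has excess at most $e_{j+1}$. The selected candidate has no larger energy, which proves the claim.

The reference model at the root is $H$. Thus $\operatorname{exc}_H(\psi)\le\Delta\varepsilon^2/2$, and (1.1) gives the error bounds.

It remains to count operations. The following bounds hold for all calls of MERGE, whether or not the models have a gap.

On an interval of length $m$, steps (S1) and (S2) and the evaluation of the energy cost $m$ times a polynomial in $r$ and $w$.

For (S3), each bond term of $H'$ is a sum of at most $q^2$ tensor products, and compression preserves this property. At any cut, $\hat H$ is therefore a sum of at most $q^2+2$ products. All vectors occurring in (S3) thus have rank at most
$$(\ell+1)(q^2+2)^\ell\,r\le\exp\bigl(C\sqrt p\,\log(2p)+Cp^{\kappa_0}\bigr)\le\exp(Cp^{\kappa_0}).$$
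Each $x_j$ is obtained from $O(\ell^2)$ inner products of such vectors and an eigenvalue problem of size at most $\ell+1$. Hence (S3) costs at most $\exp(Cp^{\kappa_0})$.

Each node requires $|\Theta|^4$ calls, and the intervals on each level have total length at most $n$. The overall cost is at most
$$Cn\log n\cdot\exp(Cp^{\kappa_0}).$$
Since $\kappa_0<\kappa$, this is at most $nT$ for a suitable constant in $T$, and also $r\le T$. ∎

### 5.2 The ground state energy

For question (II), we make the cost of a merge independent of the length of the interval.

**Theorem 5.2.** *In the setting of Theorem 5.1, and after enlarging the constant in $T$, a number $\tilde E$ with $0\le\tilde E-E\le\varepsilon^2$ can be computed:*

*(i) with $T$ operations, if all $h_i$ are equal;*

*(ii) in parallel time $T$ on $n$ processors, for arbitrary $h_i$;*

*(iii) with $T$ operations per replacement of a single term $h_i$, after $nT$ operations of preprocessing. Here the answer is correct whenever the current Hamiltonian satisfies Assumptions 1.1.*

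*Proof.* Consider a table entry on a chain with more than $2w+1$ sites. Its *interior* consists of all sites except the first $w$ and the last $w$. The reduced density matrix on the interior has a range $\mathcal V$ of dimension at most $r^2$.

We replace the interior by one site with space $\mathcal V$. We store the entry on the resulting chain of $2w+1$ sites, together with the compressions of the interior Hamiltonian and of the two adjacent bond terms. Entries on shorter chains are stored unchanged.

The window of a merge does not meet the interior of either input. Moreover, the spaces $\mathcal X$ and $\mathcal Y$ in (S1) lie in the stored subspaces. All matrices in (S1)–(S3), and the energy of the result, can therefore be computed from the stored data.

The result is a tensor train of rank at most $r$ on $O(w)$ sites of dimension at most $\max\{q,r^2\}$. Its interior contains the interiors of both inputs. The new space $\mathcal V$ is spanned by at most $r^2$ tensor trains on $O(w)$ sites. An orthonormal basis and the new compressions are obtained from their inner products and matrix elements, at a cost polynomial in $r$ and $w$.

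We have thus executed Algorithm 2.1 at a cost of $\exp(Cp^{\kappa_0})$ per node. The energy of the root entry is the required $\tilde E$.

The table of a node depends only on the terms $h_i$ inside its interval. In case (i), it depends only on the length of the interval, and at most two lengths occur on each level. In case (ii), the nodes on one level are independent. In case (iii), at most $\lceil\log_2n\rceil$ nodes contain the replaced term. In each case, $O(\log n)$ nodes are processed in sequence. ∎

**Corollary 5.3.** *Let $h_i=h$ for all $i$, and let Assumptions 1.1 hold for every length $n$, with ground state energy $E_n$. For every $\kappa>3/4$, the energy density $e_\infty=\lim_{n\to\infty}E_n/n$ can be computed to accuracy $\varepsilon\in(0,\frac12]$ with*
$$\exp\bigl(C\log^\kappa(1/\varepsilon)\bigr)=\varepsilon^{-o(1)}$$
*operations.*

*Proof.* We have $|E_{n+m}-E_n-E_m|\le1$. Hence $E_n+1$ is subadditive and $E_n-1$ is superadditive, which gives $|E_n/n-e_\infty|\le1/n$. Apply Theorem 5.2(i) with $n=\lceil2/\varepsilon\rceil$ and accuracy $\frac12$. ∎

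**Remark 5.4.** The value $3/4$ enters only through Theorem 1.2. The iteration itself contributes the factor $\exp(C\sqrt p\log(2p))$. If Theorem 1.2 is available with some exponent $\kappa_0>1/2$, then all results of this section hold for $\kappa>\kappa_0$.

## 6 Summary and conclusions

For a chain with a unique gapped ground state, finding an approximation of inverse polynomial accuracy costs $n^{1+o(1)}$ operations. Up to a subpolynomial factor, this is the cost of reading the Hamiltonian. The energy of a translation invariant chain can be found with $n^{o(1)}$ operations.

The iteration with recompression from [5] is used only on short windows, where its dependence on the number of modes is affordable. Competition between distant parts of the chain is resolved by comparing the energies of finitely many boundary models. This is why no gap for subchains and no gapped path to a simpler Hamiltonian are needed.

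The results are asymptotic. The set $\Theta$ grows very rapidly as $\Delta$ decreases, and we do not improve the dependence on the gap in [4]. We have not treated degenerate ground states or rounding errors, and the analysis does not imply convergence of DMRG itself.

## A Proofs of auxiliary results

*Proof of Lemma 3.1.* Write $K=K_X$, and let $K'\ge0$ be the sum of the corresponding operators for the blocks to the left and right of $X$. Then $K'$ commutes with $K$. The eigenvalue equation reads
$$(K+K')\Omega=B\Omega,$$
where $B$ is a constant of modulus at most $2g$ minus at most two bond terms.

For a bond term $h$, expand $\operatorname{ad}_K^j(h)$ into nested commutators with bond terms. Before the $i$-th commutator is taken, the support has at most $i+1$ consecutive sites and meets at most $i+2$ bonds. Hence
$$\|\operatorname{ad}_K^j(h)\|\le g\,(2g)^j\,(j+2)!/2 .$$
With $s=1/(4g)$, summing the exponential series gives $\|e^{sK}Be^{-sK}\|\le C_*$, where $C_*$ depends only on $g$.

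For $\phi:=e^{sK}\Omega$ we obtain
$$\|K\phi\|\le\|(K+K')\phi\|=\|e^{sK}Be^{-sK}\phi\|\le C_*\|\phi\| .$$
Thus $\|\mathbf 1(K>2C_*)\phi\|\le\frac12\|\phi\|$, and therefore
$$\|\phi\|\le2\|\mathbf 1(K\le2C_*)\phi\|\le2e^{2sC_*}.$$
Since $t_+\le e^{2st}/(2s)$, we conclude that $\langle\Omega,(K-\tau)_+\Omega\rangle\le Ce^{-2s\tau}$.

For general $\psi$, positivity of $(K-\tau)_+$ and $(K-\tau)_+\le K$ give
$$\langle\psi,(K-\tau)_+\psi\rangle\le2\langle\Omega,(K-\tau)_+\Omega\rangle+2\langle\psi-\Omega,K(\psi-\Omega)\rangle .$$
The claim follows because $K\le H-E+4g$ by (3.1). ∎

*Proof of Lemma 4.1.* Extend $H'$ by the identity on the two inner auxiliary sites. Then $V:=H'-H^0$ has norm at most $3g$. It is supported on these two sites and on the sites $k,k+1$.

The unitaries $U(t):=e^{itH'}e^{-itH^0}$ solve
$$\dot U=iU\,V(t),\qquad U(0)=\mathrm I,\qquad V(t):=e^{itH^0}Ve^{-itH^0}.$$
Let $V_W(t):=e^{itH^0_W}Ve^{-itH^0_W}$, which is supported in $W$. The Lieb–Robinson bound for nearest-neighbour interactions [17] gives
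$$\|V(t)-V_W(t)\|\le Ce^{C|t|-w}.$$
Let $U_W$ solve the same differential equation with $V_W$ in place of $V$. Then $U_W(t)$ is unitary and supported in $W$, and by Duhamel's formula,
$$\|U(t)-U_W(t)\|\le C|t|\,e^{C|t|-w}.$$

Set $\gamma=\Delta/2$ and $t_*=2p/\gamma$, and let $f$ be the centred Gaussian density of variance $2p/\gamma^2$. Then
$$\int_{\mathbb R}f(t)\,e^{it(E^0-E')}U(t)\Omega^0\,dt=\exp\bigl(-p(H'-E')^2/\gamma^2\bigr)\Omega^0 .$$
By the gap of $H'$, the right side is within $e^{-p}$ of $(\Omega'\Omega'^*\otimes\mathrm I)\Omega^0$, where $\mathrm I$ acts on the inner auxiliary sites. The map $J$ sends the latter vector to $\beta\Omega'$.

Define
$$G:=J\int_{-t_*}^{t_*}f(t)\,e^{it(E^0-E')}U_W(t)\,dt .$$
This map acts only on $W$ and has norm at most one. The Gaussian mass outside $[-t_*,t_*]$ is at most $2e^{-p}$, so that
$$\|G\Omega^0-\beta\Omega'\|\le3e^{-p}+Ct_*e^{Ct_*-w}.$$
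Since $w\ge C_1p$, the last term is at most $Ce^{-p}$ when $C_1$ is sufficiently large. ∎
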